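# The Largest Disc Covered by Simple Random Walk in Two Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to bounded factors, the radius of the largest disc that a simple random walk on $\mathbb Z^2$ covers in $n$ steps. Divided by $n^{1/4}(\log n)^{-1/8}$, this radius is tight in $(0,\infty)$. For $\alpha\in(0,1)$, the largest disc made entirely of $\alpha$-favorite sites has radius of order $n^{(1-\sqrt\alpha)/4}(\log n)^{-1/16}$. For the covered disc we also find the order of the lower deviations and the almost sure lower envelope. The problem was posed by Révész (1990) and was solved up to factors $n^{o(1)}$ by Dembo, Peres and Rosen (2007).

## 1 Introduction

Consider a discrete-time simple random walk $(S_n)_{n\ge0}$ on $\mathbb Z^2$ started at the origin. Denote its local times and their maximum by
$$\xi(x,n)=\#\{0\le j\le n:S_j=x\},\qquad \xi^*(n)=\max_x\xi(x,n),$$
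and let $D(x,r)=\{y\in\mathbb Z^2:|y-x|\le r\}$.

Sites of large local time have been studied since Erdős and Taylor [12], who conjectured that $\xi^*(n)\sim\frac1\pi(\log n)^2$. Dembo, Peres, Rosen and Zeitouni [7] proved this. They also counted the $\alpha$-favorite sites, those with $\xi(x,n)\ge\frac\alpha\pi(\log n)^2$. Later work goes beyond the leading order. Jego [14] conjectured a limit law for the maximal local time, and Rosen [21] proved tightness for its Brownian analogue. Hao, Li, Okada and Zheng [13] bounded the lower deviations of $\xi^*(n)$ and used this to show that the number of sites attaining $\xi^*(n)$ has upper limit three.

A parallel line of work concerns the sites that are visited last. The cover time of the two-dimensional torus was found to first order in [8] and to second order in [2]. Tightness was proved for the sphere in [3] and for wired planar domains by Louidor and Saglietti [17]. Limit laws are now known for wired domains [18] and for the torus [22].

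A question of Révész [20] involves both kinds of extremes. Let $R_n$ be the supremum of the radii $r$ for which some disc $D(x,r)$, $x\in\mathbb Z^2$, is contained in $\{S_0,\dots,S_n\}$. Define $R_n(\alpha)$ in the same way, requiring every site of the disc to be $\alpha$-favorite at time $n$. The question, with its version for favorite sites, is:

*How large are $R_n$ and $R_n(\alpha)$?*

Dembo, Peres and Rosen [6] proved that almost surely
$$R_n=n^{1/4+o(1)},\qquad R_n(\alpha)=n^{(1-\sqrt\alpha)/4+o(1)}.\tag{1.1}$$
To our knowledge, (1.1) has not been improved since.

### 1.1 Main results

We find the exact order of both radii. Write $X_n\asymp_{\mathbb P}x_n$ if
$$\lim_{K\to\infty}\liminf_{n\to\infty}\mathbb P\big(x_n/K\le X_n\le Kx_n\big)=1.$$

**Theorem 1.1.** We have
$$R_n\asymp_{\mathbb P} r_n:=n^{1/4}(\log n)^{-1/8}.$$

For discs of favorite sites the logarithmic correction is different, and it does not depend on $\alpha$.

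**Theorem 1.2.** For every $\alpha\in(0,1)$,
$$R_n(\alpha)\asymp_{\mathbb P} n^{(1-\sqrt\alpha)/4}(\log n)^{-1/16}.$$

Theorem 1.1 also gives the order of the lower deviations of $R_n$, and a law of the iterated logarithm of Chung's type.

**Proposition 1.3.** There are $c,C>0$ such that for all large $n$ and all $1\le x\le n^{1/5}$,
$$e^{-Cx^4}\le\mathbb P(R_n\le r_n/x)\le Ce^{-cx^4}.\tag{1.2}$$
Moreover, almost surely,
$$0<\liminf_{n\to\infty}\frac{R_n\,(\log n)^{1/8}(\log\log n)^{1/4}}{n^{1/4}}<\infty.\tag{1.3}$$

### 1.2 Sketch of the proof

Put $N=\sqrt n$, and call $\sqrt{\pi\times\text{average local time}}$ the *thickness* of a disc. By Rosen's theorem, the thickest disc of radius $\ell$ has thickness $2\log(N/\ell)-\log\log(N/\ell)+O(1)$. By the theorem of Louidor and Saglietti, a disc with wired boundary is covered once its thickness reaches $2\log\ell-\frac12\log\log\ell+O(1)$. The two quantities agree when $\ell\asymp r_n$. At leading order this is the balance found in [6]. We use both theorems as inputs.

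There are two obstacles. First, the thickest disc is selected by the walk, so the excursions into it need not resemble those in a wired disc. A relative error of $1/\log n$ in their intensity already changes the radius by a constant factor. Second, thinner discs are far more numerous, and one of them might be covered by luck.

Our main tool is a substitute for the Markov property of the Gaussian free field. To the endpoints of the excursions into a disc we attach a function $I(x,y)$ of two sites. It is harmonic in each variable, and it is an exact martingale as the disc shrinks (Lemma 2.4). Its minimum and maximum determine two wired models between which the excursions can be sandwiched (Lemma 4.2).

We then screen the discs in three rounds.

1. The number of discs in which $\sqrt{\pi I}$ stays within $s$ of the maximal thickness is at most exponential in $s$. Otherwise one of them would contain a smaller disc thicker than Rosen's theorem allows.
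2. The martingale increments have Gaussian tails, which beat this count. Harmonicity contracts oscillations from one scale to the next. Together these facts show that $\sqrt{\pi I}$ is constant up to $O(1)$ in every nearly maximal disc (Proposition 3.1).
3. A disc that falls short of the covering threshold by $s$ is covered with probability at most $\exp(-s^{3/2})$ (Proposition 4.1). This also beats the count.

Several ideas are borrowed. Conditioning on excursion endpoints goes back to [7]. Counting near-maxima by perturbing the field is adapted from work on the Gaussian free field [10, 4]. The sandwich uses the soft local times of Popov and Teixeira [19], which were applied to planar cover times in [5]. Abe [1] used the isomorphism theorem to study minimal local times.

**Remark 1.4.** The following questions remain open.

1. We do not prove a limit law. We expect $R_n/r_n$ to converge to a Fréchet variable of index $8$, with a random scale given by the critical chaos of [14].
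2. Suppose that each site must be visited $\beta^2/\pi$ times, with $1\ll\beta\ll\log n$. We expect the order $n^{1/4}e^{-\beta/4}\beta^{1/16}(\log n)^{-1/8}$, which interpolates between the two theorems.
3. What is the almost sure upper envelope of $R_n$?

### 1.3 Organization and conventions

Section 2 contains the cited results, the decomposition of local time and the wired model. Section 3 describes the nearly maximal discs. Theorems 1.1 and 1.2 are proved in Section 4, and Proposition 1.3 in the Appendix.

The letters $c,C$ denote positive constants that may vary between occurrences. They may depend on $\alpha$ and on the exponent $\delta$ below, but on nothing else. Numbered constants are fixed. We write $f\asymp g$ if $cg\le f\le Cg$, and $O_{\mathbb P}(1)$ for a tight family.

## 2 Preliminaries

For $V\subset\mathbb Z^2$, let $\partial V$ be its outer boundary. For the walk started at $x$, let $G_V(x,y)$ be the expected number of visits to $y$ before it leaves $V$, and let $H_V(x,b)$ be the probability that it leaves $V$ at $b$. Let $\tau_N$ be the exit time from $D(0,N)$. The following estimates are classical; see [16, Chapters 4 and 6].

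**Lemma 2.1.** Let $\ell$ be large and $D=D(z,8\ell)$.

(i) For $x,y\in D$ we have $G_D(x,y)\le C\log\frac{32\ell}{1+|x-y|}$. For $x,y\in D(z,5\ell)$ and $b\in\partial D$ we have $G_D(x,y)\ge c$ and $H_D(x,b)\asymp H_D(y,b)$.

(ii) If $f$ is harmonic on $D(z,\ell)$ and $x,y\in D(z,\ell/2)$, then
$$|f(x)|\le \frac C{\ell^{2}}\sum_{D(z,\ell)}|f|,\qquad |f(x)-f(y)|\le C\,\frac{|x-y|}{\ell}\,\operatorname*{osc}_{D(z,\ell)}f .$$

(iii) Let $z'\in D(z,\ell)$, $C\le\ell'\le\ell/8$ and $j=\log(\ell/\ell')$. From outside $D(z',8\ell')$, the walk leaves $D$ before hitting $D(z',4\ell')$ with probability at least $c/j$. From outside $D(z',\ell)$, it hits $D(z',\ell')$ before leaving $D$ with probability at most $C/j$.

Next we turn to thick discs. Set $\mathfrak m(t)=2\log t-\log\log t$ and
$$\Theta_n(z,\ell)=\Big(\frac{\pi}{|D(z,\ell)|}\sum_{x\in D(z,\ell)}\xi(x,n)\Big)^{1/2},\qquad \Theta^*(N,\ell)=\max_z\Theta_{\tau_N}(z,\ell).$$

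**Theorem 2.2** (Rosen [21]). Run a planar Brownian motion from the origin until it leaves the unit disc. Let $\mu^*(\varepsilon)$ be the largest time it spends in a disc of radius $\varepsilon$, divided by $\pi\varepsilon^2$. Then $\sqrt{2\pi\mu^*(\varepsilon)}-\mathfrak m(1/\varepsilon)$ is tight as $\varepsilon\to0$.

**Lemma 2.3.** Fix $\delta>0$. As $N\to\infty$, the variables $\Theta^*(N,\ell)-\mathfrak m(N/\ell)$ are tight, uniformly in $N^\delta\le\ell\le N^{1-\delta}$. For such $\ell$, large $N$ and $0\le w\le\log N$,
$$\mathbb P\big(\Theta^*(N,\ell)\ge\mathfrak m(N/\ell)+w\big)\le Ce^{-w/2}.\tag{2.1}$$

*Proof.* The two diagonal coordinates of $S$ are independent. So by [15] there is a Brownian motion $B$ such that, with probability tending to one, $\tau_{3N}\le N^3$ and $|S_{\lfloor t\rfloor}-B_{t/2}|\le C\log N$ for all $t\le N^3$.

On this event, consider the number of visits to $D(z,\ell)$ before $\tau_N$. It is at most twice the time that $B$ spends within distance $\ell+C\log N$ of $z$ before reaching radius $2N$. It is at least twice the time that $B$ spends within distance $\ell-C\log N$ of $z$ before reaching radius $N/2$. Since $\ell\ge N^\delta$ and $|D(z,\ell)|=\pi\ell^2(1+O(1/\ell))$, tightness follows from Theorem 2.2 by scaling.

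Let $p$ be the probability in (2.1). Take $k=\lfloor\frac12e^{(w-K)/2}\rfloor$ with $K$ a large constant; we may assume $k\ge1$. Put $N'=k(N+1)$. The walk up to $\tau_{N'}$ contains $k$ independent copies of the walk up to $\tau_N$, and $\mathfrak m(N'/\ell)+K\le\mathfrak m(N/\ell)+w$. Tightness at $N'$, with $\delta/2$ in place of $\delta$, gives $(1-p)^k\ge1/2$. Hence $p\le1/k$. ∎

We now decompose the local time. Fix $N$, and write $\tau=\tau_{6N}$ and $\Theta=\Theta_\tau$. A *cell* $Q=(z,\ell)$ consists of three discs: the *core* $D(z,\ell)$, the *gate* $D(z,4\ell)$ and the *hull* $D=D(z,8\ell)$. We always assume that $\ell$ is large and that $D\cup\partial D\subset D(0,6N)\setminus\{0\}$.

A *bridge* of $Q$ starts when the walk enters the gate and ends when it next leaves the hull. The next bridge starts at the next entrance to the gate. Let $M$ be the number of bridges before $\tau$, and let $a_i,b_i$ be the endpoints of the $i$-th one.

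A family of cells is *separated* if the sets $D\cup\partial D$ are disjoint. For such a family, delete the interiors of all its bridges from $(S_n)_{n\le\tau}$, and let $\mathcal F$ be the $\sigma$-algebra generated by what remains. The probability of a path is a product over its steps. Hence, given $\mathcal F$, the bridges are independent, and each is a simple random walk from $a_i$ conditioned to leave the hull at $b_i$.

For $x,y\in D(z,3\ell)$ define the $\mathcal F$-measurable functions
$$I_Q(x,y)=\sum_{i=1}^M\frac{G_D(a_i,x)\,H_D(y,b_i)}{H_D(a_i,b_i)},\qquad h_Q(x,y)=\sqrt{\pi I_Q(x,y)}.$$
The function $I_Q$ is harmonic in each variable. Let $h^-(Q)$ and $h^+(Q)$ be the minimum and maximum of $h_Q$ over pairs of points of the core. By Lemma 2.1(i), each summand of $I_Q$ lies in $[c,C]$, so
$$h^-(Q)\asymp h^+(Q)\asymp\sqrt M.\tag{2.2}$$

In the next three lemmas, $Q=(z,\ell)$ belongs to a separated family with $\sigma$-algebra $\mathcal F$. A *subcell* of $Q$ is a cell $Q'=(z',\ell')$ whose hull $D'$ lies in the core of $Q$.

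**Lemma 2.4.** For $x$ in the core of $Q$, we have $\mathbb E[\xi(x,\tau)\mid\mathcal F]=I_Q(x,x)$. For a subcell $Q'$ and $x,y\in D(z',3\ell')$,
$$\mathbb E[I_{Q'}(x,y)\mid\mathcal F]=I_Q(x,y).$$

*Proof.* A bridge from $a$ to $b$ is the Doob transform of the walk by $H_D(\cdot,b)$. This gives the first claim.

Let $e(a')$ be the expected number of $Q'$-bridges starting at $a'$, for the unconditioned walk from $a$ killed on leaving $D$. Inside a bridge from $a$ to $b$, the expected number of $Q'$-bridges from $a'$ to $b'$ is $e(a')H_{D'}(a',b')H_D(b',b)/H_D(a,b)$. So the mean contribution of this bridge to $I_{Q'}(x,y)$ is
$$\frac1{H_D(a,b)}\Big(\sum_{a'}e(a')G_{D'}(a',x)\Big)\Big(\sum_{b'}H_{D'}(y,b')H_D(b',b)\Big).$$
The first bracket is $G_D(a,x)$, since every visit to $x$ occurs during a $Q'$-bridge. The second is $H_D(y,b)$. ∎

We record three moment bounds. Let $Y$ be the number of visits of one bridge to a set $E\subset D(z,2\ell)$, and let $\Sigma(E)=\sup_x\sum_{y\in E}G_D(x,y)$. The Markov property and Lemma 2.1(i) give, for integers $p\ge1$,
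$$\mathbb EY\le C\Sigma(E),\qquad \mathbb EY^p\le p!\,(C\Sigma(E))^{p-1}\,\mathbb EY.\tag{2.3}$$

Next let $Y'$ be the number of $Q'$-bridges inside one bridge of $Q$, and put $j=\log(\ell/\ell')$. For the unconditioned walk, the mean of $Y'$ is at most $Cj$ by Lemma 2.1(iii). By Lemma 2.1(i) the same holds for the conditioned walk started anywhere in $D(z,5\ell)$. Iterating Markov's inequality gives
$$\|Y'\|_p\le Cpj.\tag{2.4}$$

Finally, if $Y_1,\dots,Y_M$ are independent and $\|Y_i\|_p\le ap$ for all $p\ge1$, Bernstein's inequality gives
$$\Big\|\sum_i(Y_i-\mathbb EY_i)\Big\|_p\le Ca\big(\sqrt{pM}+p\big).\tag{2.5}$$

**Lemma 2.5.** Let $\lambda>0$.

(a) Let $Q'$ be a subcell and $j=\log(\ell/\ell')$. Given $\mathcal F$, with probability at least $1-Ce^{-c\lambda^2/j^2}$ we have $|h_{Q'}(x,y)-h_Q(x,y)|\le\lambda$ for all $x,y$ in the core of $Q'$.

(b) Given $\mathcal F$, with probability at least $1-Ce^{-c\lambda^2}$ we have $h^-(Q)-\lambda\le\Theta(z',\ell/2)\le h^+(Q)+\lambda$ for all $z'\in D(z,\ell/2)$.

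*Proof.* We may assume $M\ge1$. All norms are conditional on $\mathcal F$.

(a) Let $F=I_{Q'}-I_Q$. By Lemma 2.4, (2.4) and (2.5), we have $\|F(x,y)\|_p\le Cj(\sqrt{pM}+p)$ for $x,y\in D(z',3\ell')$. By Lemma 2.1(ii), applied in each variable, the supremum of $|F|$ over the core of $Q'$ is at most $C$ times its average over $D(z',3\ell')^2$. So the supremum satisfies the same moment bound. Taking $p=t^2\ge1$, we get
$$\sup|F|\le Cj(t\sqrt M+t^2)$$
with probability at least $1-e^{-t^2}$. Now use $I_Q\ge cM$ and $|\sqrt u-\sqrt v|\le\min\{|u-v|/\sqrt v,\sqrt{|u-v|}\}$. These give $\sup|h_{Q'}-h_Q|\le Cjt$.

(b) By Lemma 2.4, the conditional mean of $\Theta(z',\ell/2)^2$ lies between $h^-(Q)^2$ and $h^+(Q)^2$. Let $X(z')$ be the deviation from this mean. Since $\sum_yG_D(x,y)^2\le C\ell^2$, the Cauchy–Schwarz inequality gives $\Sigma(E)\le C\ell|E|^{1/2}$. The symmetric difference of $D(z',\ell/2)$ and $D(z'',\ell/2)$ has at most $C\ell|z'-z''|$ sites. So (2.3) and (2.5) give
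$$\|X(z')\|_p\le C(\sqrt{pM}+p),\qquad\|X(z')-X(z'')\|_p\le C\Big(\frac{|z'-z''|}\ell\Big)^{1/2}(\sqrt{pM}+p).$$
Chain over nets of mesh $2^{-k}\ell$. For $p\ge8$ this yields
$$\big\|\sup|X|\big\|_p\le C\sum_{k\ge0}4^{k/p}2^{-k/2}(\sqrt{pM}+p)\le C(\sqrt{pM}+p).$$
Conclude as in (a). ∎

We also need a lower bound on the probability that the thickness increases.

**Lemma 2.6.** There is $C_0$ with the following property. If $\ell'=\ell e^{-j}$ is large and $C_0\le j\le h^-(Q)/C_0$, then
$$\mathbb P\big(\Theta(z,\ell')\ge h^-(Q)+4j\mid\mathcal F\big)\ge e^{-C_0j}.$$

*Proof.* Write $\Theta(z,\ell')^2=\sum_{i\le M}Y_i$, with one term for each bridge. Its conditional mean is at least $h^-(Q)^2$. By (2.2), it suffices that the sum exceeds its mean by $Cj\sqrt M$.

We have $\mathbb EY_i\asymp1$ and $\Sigma(D(z,\ell'))\le Cj\ell'^2$. So (2.3) gives $\mathbb EY_i^2\le Cj$ and $\mathbb EY_i^4\le Cj^3$. Also $\mathbb P(Y_i>0)\le C/j$ by Lemma 2.1, so $\mathbb EY_i^2\ge cj$. Thus $\operatorname{Var}Y_i\asymp j$ when $C_0$ is large.

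Consider a centered sum of $M'\ge j$ of the $Y_i$. Its variance is of order $jM'$, and its fourth moment is at most $C(j^2M'^2+j^3M')\le C(jM')^2$. By the Paley–Zygmund inequality applied to its positive part, it exceeds $c\sqrt{jM'}$ with probability at least $c$.

Split the bridges into $q=\lceil Aj\rceil$ groups of nearly equal size, where $A$ is a large constant. If $C_0$ is large in terms of $A$, each group has at least $j$ members. With probability at least $c^q$, the total then exceeds its mean by $cq\sqrt{jM/q}\ge c\sqrt A\,j\sqrt M$. Choose $A$ first and then $C_0$. ∎

### 2.1 A model case: the wired disc

Let $U=U_u$ be the lattice approximation of the disc of radius $u$ used in [17, 18]. It differs from $D(0,u)$ only within a bounded distance of the boundary. Glue its complement into one vertex $\partial$. Run from $\partial$ the continuous-time walk that crosses each edge at rate one.

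Let $\Pi_v$ be the collection of excursions from $\partial$ made until the time spent at $\partial$ equals $v/4$. It is a Poisson process, and it visits each site of $U$ on average $v$ times.

**Theorem 2.7** (Louidor and Saglietti [17, 18]). Let $T_u$ be the cover time of this walk and $X_u$ the last site to be visited.

(i) The sequence $\sqrt{T_u/|U|}-\frac1{\sqrt\pi}\big(\log u-\frac14\log\log u\big)$ is tight.

(ii) The sequence $X_u/u$ converges in law to a random point of the open unit disc.

**Theorem 2.8** (Ding, Roy and Zeitouni [9]). Consider centered Gaussian fields on boxes of side $u$ in $\mathbb Z^2$ whose covariances equal $\log\frac u{1+|x-y|}+O(1)$, uniformly in $u,x,y$. Then their maxima equal $2\log u-\frac34\log\log u+O_{\mathbb P}(1)$.

Say that a set is *$\beta$-covered* if each of its sites is visited at least $\max\{1,\beta^2/\pi\}$ times. We consider two cases: either $\beta=0$, or $\beta\asymp\log u$. Put
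$$\chi(u)=\beta+2\log u-\kappa\log\log u,\qquad \kappa=\begin{cases}1/2,&\beta=0,\\ 3/4,&\beta\asymp\log u.\end{cases}$$

**Lemma 2.9.** There is $\theta\in(0,1)$ such that the following hold for $A=D(0,\theta u)$.

(a) For every $\varepsilon>0$ there is $K$ such that, for large $u$ and $\sqrt{\pi v}\ge\chi(u)+K$, the set $A$ is $\beta$-covered by $\Pi_v$ with probability at least $1-\varepsilon$.

(b) There is $K$ such that, for large $u$ and $\sqrt{\pi v}\le\chi(u)-K$, this probability is at most $1/4$.

*Proof.* By monotonicity we may assume $\sqrt{\pi v}=\chi(u)\pm K$.

*The case $\beta=0$.* Put $t=v/4$. The total time elapsed when the time at $\partial$ reaches $t$ has mean $t(|U|+1)$. Its variance is at most $Ct\sum_{x,y}G_U(x,y)\le Ctu^4$. After division by $|U|$, its square root is therefore $\sqrt t+O_{\mathbb P}(1)$.

By Theorem 2.7(i), the value of $\sqrt{\pi v}$ at which $U$ becomes covered is $\chi(u)+O_{\mathbb P}(1)$. This gives (a). By Theorem 2.7(ii), we can choose $\theta$ with $\mathbb P(X_u\in A)\ge7/8$ for large $u$. On that event $A$ is not covered before $U$ is, which gives (b).

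*The case $\beta\asymp\log u$.* Take $\theta=1/2$. Let $\xi_x$ be the number of visits of $\Pi_v$ to $x$, and put $f_x=\sqrt{\pi\xi_x}$. Given $\xi$, let $\Gamma_x$ be independent Gamma variables of shape $\xi_x$. Let $\phi$ be an independent centered Gaussian field with covariance $\frac\pi2G_U$. The generalized second Ray–Knight theorem [11] states that
$$F:=\sqrt{\pi\Gamma+\phi^2}\ \overset{d}{=}\ \big|\phi+\sqrt{\pi v}\big|.$$
Let $g_x$ be independent standard normal variables and fix $\lambda\ge0$. Apply Theorem 2.8 to $\phi$ and to $\phi+\lambda g$, on a box inside $A$ and on the smallest box containing $A$. We get
$$\min_A(F+\lambda g)=\beta\pm K+O_{\mathbb P}(1),\tag{2.6}$$
where the error term does not depend on $K$ as $u\to\infty$.

For (a), let $x$ minimize $f$ on $A$, and suppose that $f_x<\beta$. Given $\xi$, we have $\pi\Gamma_x\le\beta^2+\beta\, O_{\mathbb P}(1)$ and $\phi_x^2=\beta\, O_{\mathbb P}(1)$. So $F_x\le\beta+O_{\mathbb P}(1)$. By (2.6) with $\lambda=0$, this has small probability when $K$ is large.

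For (b), put $y_x=f_x-\beta$. Suppose that the event $E=\{\min_Ay\ge0\}$ has probability at least $1/4$. On $E$, the Chernoff bound for Gamma variables gives
$$\mathbb P(F_x\le\beta-K/2\mid\xi)\le w_x:=e^{-c_1(y_x+K/2)^2}.$$
By (2.6), $\min_AF\le\beta-K/2$ with probability close to one when $K$ is large. Hence, with probability at least $1/8$, the event $E$ holds and $\sum_Aw_x\ge1/2$. Fix such a $\xi$.

Call $x$ *tame* if $F_x\le f_x+K$. Since $f_x\ge\beta$, each site of $A$ is tame with probability at least $3/4$ when $K$ is large. By Markov's inequality, with probability at least $1/2$ the weights $w_x$ of the tame sites sum to at least $1/4$. Take $\lambda^2=36/c_1$. Given $\xi$ and $F$, each tame site independently satisfies $F_x+\lambda g_x\le\beta-2K$ with probability at least
$$\tfrac14e^{-(y_x+3K)^2/\lambda^2}\ge w_x/4.$$
So $\mathbb P(\min_A(F+\lambda g)\le\beta-2K)\ge\frac1{16}(1-e^{-1/16})$. For large $K$ and $u$ this contradicts (2.6). ∎

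## 3 The nearly maximal discs

Fix $\delta\in(0,1/2)$ and let $N^\delta\le\ell_0\le N^{3/5}$. Put $m=\mathfrak m(N/\ell_0)$. Define the *deficit* and the *oscillation* of a cell by
$$d(Q)=(m-h^-(Q))_+,\qquad \omega(Q)=h^+(Q)-h^-(Q).$$

By Lemma 2.1(ii) and (2.2), we can fix a constant $\Lambda\ge20$ with the following property. If $Q=(z,\ell)$ and the hull of $Q'=(z',\ell/\Lambda)$ lies in $D(z,\ell/2)$, then
$$\operatorname{osc}\{h_Q(x,y):x,y\text{ in the core of }Q'\}\le\omega(Q)/10.\tag{3.1}$$

Let $\ell_i=\Lambda^i\ell_0$ for $0\le i\le J$, where $J$ is the largest index with $\ell_J\le N/100$. Let $\mathcal W=\{x:N\le|x|\le5N\}$. The cells of *level* $i$ are the cells $(z,\ell_i)$ with $z\in\lfloor\ell_i/10\rfloor\mathbb Z^2$ at distance at most $\ell_i$ from $\mathcal W$. They split into a bounded number of separated families.

To each cell $Q$ of level $i<J$ assign a *parent* $\hat Q$ of level $i+1$ whose center is within $\ell_{i+1}/10$ of that of $Q$. Then (3.1) applies to $\hat Q$ and $Q$, and each parent has a bounded number of children.

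Restricting to $\mathcal W$ costs nothing, for the following reason. The piece of the walk from $\tau_{3N}$ until it leaves $D(S_{\tau_{3N}},N)$ is a translated copy of $(S_n)_{n\le\tau_N}$. It ends before $\tau$, and it stays at distance at least $N/2$ from the complement of $\mathcal W$. We call it the *middle piece*.

**Proposition 3.1.** There is $C_1$ with the following property. For every $\varepsilon>0$ there is $K$ such that, for large $N$ and every $\ell_0$ as above, with probability at least $1-\varepsilon$ the cells of level $0$ satisfy:

(i) $h^+(Q)\le m+5K-0.9\,d(Q)$ for every $Q$;

(ii) for every integer $s\ge0$, at most $e^{C_1(K+s)}$ cells have $d(Q)\le s$;

(iii) some cell has $d(Q)\le8K$.

*Proof.* Call an event *likely* if its probability tends to one, uniformly in $\ell_0$, as $N\to\infty$ and then $K\to\infty$.

**Step 1: counting.** We show it is likely that
$$\#\{Q\text{ of level }i:d(Q)\le s\}\le e^{C_1(K+i+s)}\quad\text{for all integers }0\le i\le J,\ s\ge0.\tag{3.2}$$
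Put $w=K+i+s$, and let $c_2\le\delta/2$ be a small constant. Each level has at most $CN^2$ cells. So for $w>c_2\log N$ the bound holds automatically if $C_1$ is large.

Suppose $w\le c_2\log N$. Put $\ell'=\ell_0e^{-w}\ge N^{\delta/2}$ and $j=\log(\ell_i/\ell')$, so that $w\le j\le(1+\log\Lambda)w$. A cell $(z,\ell_i)$ with $d(Q)\le s$ has $h^-(Q)\ge m-w\ge\frac12\log N$. So Lemma 2.6 applies when $c_2$ is small and $K$ is large. Given $\mathcal F$, the event
$$\Theta(z,\ell')\ge m+3w$$
has probability at least $e^{-Cw}$, and these events are independent within a family.

If the family contains $e^{Cw}$ such cells, one of these events occurs with conditional probability at least $1/2$. But $m+3w\ge\mathfrak m(N/\ell')+w$. By (2.1), the family contains that many such cells with probability at most $Ce^{-w/2}$. Summing over families, $i$ and $s$, we see that (3.2) fails with probability at most $Ce^{-K/2}$.

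**Step 2: the maximum.** It is likely that
$$h^-(Q)\le m+K\quad\text{for all }Q\text{ of level }0.\tag{3.3}$$
Indeed, if a family contains a cell violating (3.3), choose one in an $\mathcal F$-measurable way. By Lemma 2.5(b), it satisfies $\Theta(z,\ell_0/2)\ge m+K-C$ with conditional probability at least $1/2$. Now apply Lemma 2.3.

**Step 3: increments.** Let $\nu(Q)$ be the maximum of $|h_Q-h_{\hat Q}|$ over pairs of points in the core of $Q$. We show it is likely that
$$\nu(Q)\le K+i+d(\hat Q)/100\quad\text{for all }Q\text{ of level }i<J.\tag{3.4}$$
Fix a family of level $i+1$. The event that its cells obey the bounds in (3.2) belongs to its $\sigma$-algebra. On that event, by Lemma 2.5(a), the conditional probability that some child violates (3.4) is at most
$$C\sum_{s\ge0}e^{C_1(K+i+s+2)}\,e^{-c(K+i+s/100)^2}.$$
The sum of these bounds over $i$ tends to zero as $K\to\infty$.

The same argument with Lemma 2.5(b) shows it is likely that, for all $Q=(z,\ell_0)$ of level $0$,
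$$\Theta(z',\ell_0/2)\le h^+(Q)+K+d(Q)/100\quad\text{for all }z'\in D(z,\ell_0/2).\tag{3.5}$$

**Step 4: flatness.** We show it is likely that
$$\omega(Q)\le4(K+i)+d(Q)/10\quad\text{for all }Q\text{ of level }i\le J.\tag{3.6}$$
Since $\ell_J\asymp N$, level $J$ has a bounded number of cells, each with a tight number of bridges. By (2.2), it is likely that (3.6) holds at level $J$.

Assume (3.4), and assume (3.6) at level $i+1$. Let $Q$ have level $i$, and put $a=K+i+1$. Write $d,\omega,\nu$ for the quantities of $Q$, and $\hat d,\hat\omega$ for those of $\hat Q$. Since $h^-(Q)\le h^-(\hat Q)+\hat\omega+\nu$, we have
$$\hat d\le d+\hat\omega+\nu\le d+5a+0.11\,\hat d,$$
so $\hat d\le1.2\,d+6a$. By (3.1),
$$\omega\le\hat\omega/10+2\nu\le2.4\,a+0.03\,\hat d\le2.6\,a+d/10.$$
For $K\ge2$ this gives (3.6) at level $i$, and the claim follows by downward induction.

**Step 5: conclusion.** Item (ii) is part of (3.2). At level $0$, (3.3) gives $h^-(Q)\le m+K-d(Q)$. Together with (3.6), this gives (i).

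By Lemma 2.3 applied to the middle piece, it is likely that $\Theta(z',\ell_0/2)\ge m-K$ for some $z'\in\mathcal W$. Take a cell $Q$ of level $0$ centered within $\ell_0/10$ of $z'$. By (3.5) and (i),
$$m-K\le m+6K-0.89\,d(Q).$$
This gives (iii). ∎

## 4 Covered discs

We first state the estimate for a single cell and deduce the theorems from it. Its proof is postponed to Section 4.2. Covering refers to the walk up to time $\tau$.

**Proposition 4.1.** Let $Q=(z,\ell)$ belong to a separated family with $\sigma$-algebra $\mathcal F$. Suppose that $\beta=0$ or $\beta\asymp\log\ell$. The following hold for large $\ell$, with probabilities conditional on $\mathcal F$.

(a) For every $\varepsilon>0$ there is $K$ such that, if $h^-(Q)\ge\chi(\ell)+K$, then $D(z,\theta\ell/3)$ is $\beta$-covered with probability at least $1-\varepsilon$.

(b) There is $K_0$ such that, if $h^+(Q)\le\chi(\ell)-K_0$, then the core is $\beta$-covered with probability at most $1/2$.

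(c) There is $s_0$ such that, if $h^+(Q)\le\chi(\ell)-s$ with $s\ge s_0$, then the core is $\beta$-covered with probability at most $\exp(-s^{3/2})$.

### 4.1 Proof of Theorems 1.1 and 1.2

Let $\alpha\in[0,1)$ and $\beta=\sqrt\alpha\log n$, where $\alpha=0$ corresponds to Theorem 1.1. Let $N$ be a fixed multiple of $\sqrt n$, and set
$$r=N^{1/2}e^{-\beta/4}(\log N)^{-(1-\kappa)/4}.$$
Since $(1-\kappa)/4$ equals $1/8$ or $1/16$, the number $r$ has the order claimed in the theorems. For fixed $T\in\mathbb R$, take $\ell_0=e^Tr$. For large $n$, Section 3 applies with $\delta=(1-\sqrt\alpha)/4$, and
$$\chi(\ell_0)-m=\beta+4\log\ell_0-2\log N+(1-\kappa)\log\log N+O(1)=4T+O(1).\tag{4.1}$$
The error is bounded independently of $T$ as $n\to\infty$. Fix $\varepsilon>0$ and take $K$ from Proposition 3.1. It does not depend on $T$.

*Upper bound.* Choose $N$ so that $\mathbb P(\tau_N<n)\le\varepsilon$, and take $T$ large and positive. By (4.1), a cell satisfying (i) has
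$$\chi(\ell_0)-h^+(Q)\ge T+0.9\,d(Q).$$
Fix a family of level $0$. The event that its cells obey (i) and (ii) belongs to its $\sigma$-algebra. On that event, by Proposition 4.1(c), some core in the family is $\beta$-covered with conditional probability at most
$$\sum_{s\ge0}e^{C_1(K+s+1)}\exp\big(-(T+0.9s)^{3/2}\big).$$
This tends to zero as $T\to\infty$. So, for large $T$, with probability at least $1-2\varepsilon$ no core of level $0$ is $\beta$-covered.

Every disc of radius $2\ell_0$ centered in $\mathcal W$ contains such a core. On the same event, therefore, the middle piece $\beta$-covers no disc of radius $2\ell_0$. Hence the walk $\beta$-covers a disc of radius $2e^Tr$ by time $n$ with probability at most $3\varepsilon$.

*Lower bound.* Choose $N$ so that $\mathbb P(\tau_{6N}>n)\le\varepsilon$, and take $T$ large and negative. By (4.1), a cell with $d(Q)\le8K$ has
$$h^-(Q)\ge\chi(\ell_0)+4|T|-8K-C.$$
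In each family that contains such a cell, choose one measurably with respect to the $\sigma$-algebra of that family. The number of families is bounded. So by Proposition 4.1(a), for large $|T|$, with probability at least $1-\varepsilon$ every chosen cell contains a $\beta$-covered disc of radius $\theta\ell_0/3$.

By (iii), at least one cell is chosen with probability at least $1-\varepsilon$. Hence the walk $\beta$-covers a disc of radius $\theta e^Tr/3$ by time $n$ with probability at least $1-3\varepsilon$. ∎

### 4.2 Proof of Proposition 4.1

Put $u=\lfloor\ell/2\rfloor$. Translate the sets $U$ and $A$ of Section 2.1 so that they are centered at $z$. Then $U\cup\partial U$ lies in the core.

A *crossing* starts when the walk enters $A$ for the first time since it was last outside $U$, and ends when it next leaves $U$. The crossings contain all visits to $A$. Let $\mathrm{es}(x,y)$ be the probability that the walk from $x\in A$ leaves $U$ at $y$ before returning to $A$, and let $\mathrm{es}(x)=\sum_y\mathrm{es}(x,y)$. By time reversal, the crossings of $\Pi_v$ form a Poisson process $\mathcal P_v$ of intensity $v\mu$. Here
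$$\mu(\gamma)=\mathrm{es}(x)\,\mathbb P^x(\gamma)$$
for a path $\gamma$ that starts at $x\in A$ and is stopped on leaving $U$.

**Lemma 4.2.** Given $\mathcal F$, the crossings made before $\tau$ can be coupled with $(\mathcal P_v)_{v\ge0}$ so that the following holds for every $\varepsilon\in(0,1)$. With probability at least $1-\varepsilon$, they contain $\mathcal P_{v^-}$ and are contained in $\mathcal P_{v^+}$, where
$$\sqrt{\pi v^\pm}=\big(h^\pm(Q)\pm C/\varepsilon\big)_+.$$

*Proof.* We use the soft local time construction [19, Section 4], which states the following. Suppose that, given $Z_1,\dots,Z_{k-1}$, the variable $Z_k$ has density $g_k$ with respect to $\mu$. Then $(Z_k)$ can be built together with a Poisson process of intensity $\mu\otimes dv$ and i.i.d. standard exponential variables $e_k$, independent of $(Z_k)$. In this construction, for every $k$, the points $Z_1,\dots,Z_k$ are exactly the Poisson points lying under the graph of $e_1g_1+\dots+e_kg_k$.

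List the crossings bridge by bridge. Mark the end of each bridge by an extra symbol of $\mu$-mass one. Suppose that the current bridge ends at $b$ and has reached the point $w$, which is either its starting point or the end of its last crossing. At a path from $x\in A$ to $y\in\partial U$, the next term has density
$$g(x,y)=\frac{H_{D\setminus A}(w,x)}{\mathrm{es}(x)}\cdot\frac{H_D(y,b)}{H_D(w,b)}.$$
Let $\mathcal G(x,y)=\sum_ke_kg_k(x,y)$, summed over the whole list. The crossings lie between $\mathcal P_{\min\mathcal G}$ and $\mathcal P_{\max\mathcal G}$. It remains to estimate $\mathcal G$.

*The mean.* The quantity $\mathbb E\mathcal G(x,y)\,\mu(\gamma)$ is the expected number of crossings equal to $\gamma$. Consider the unconditioned walk from $a$, killed on leaving $D$, and decompose at its last visit to $\partial U$ before a crossing. By time reversal, the expected number of crossings starting at $x$ is $\sum_{y'\in\partial U}G_D(a,y')\,\mathrm{es}(x,y')$. Inserting the Doob transform and summing over the bridges gives
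$$\mathbb E\mathcal G(x,y)=\sum_{y'\in\partial U}\frac{\mathrm{es}(x,y')}{\mathrm{es}(x)}\,I_Q(y',y)\in\Big[\frac{h^-(Q)^2}\pi,\frac{h^+(Q)^2}\pi\Big].\tag{4.2}$$

*The fluctuations.* Let $\mathcal C=\partial D(z,\frac{1+\theta}2u)$. Let $q(x,x')$ be the probability that the walk from $x$ first hits $\mathcal C$ at $x'$, before returning to $A$. Let $\psi(x')\ge c$ be the probability that the walk from $x'\in\mathcal C$ leaves $U$ before hitting $A$. By the Markov property and time reversal,
$$\mathrm{es}(x)=\sum_{x'\in\mathcal C}q(x,x')\psi(x'),\qquad H_{D\setminus A}(w,x)=\sum_{x'\in\mathcal C}q(x,x')\,G_{D\setminus A}(x',w).$$
So $\mathcal G(x,y)$ is an average over $x'\in\mathcal C$, with deterministic weights, of $F(x',y)/\psi(x')$, where
$$F(x',y)=\sum_ke_k\,G_{D\setminus A}(x',w_k)\,\frac{H_D(y,b^{(k)})}{H_D(w_k,b^{(k)})}.$$
Here $w_k$ and $b^{(k)}$ are the values of $w$ and $b$ at step $k$.

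For $x'$ within distance $c\ell$ of $\mathcal C$ and $y\in D(z,3\ell)$, the function $F$ is harmonic in each variable, and its $k$-th term is at most $Ce_k$. The contributions of different bridges are independent. The number of crossings in one bridge has bounded second moment, by the argument for (2.4). Thus $\operatorname{Var}F(x',y)\le CM$. Lemma 2.1(ii), applied in each variable, now gives
$$\mathbb E\max|\mathcal G-\mathbb E\mathcal G|\le C\,\mathbb E\max_{\mathcal C\times\partial U}|F-\mathbb EF|\le C\sqrt M.$$
The lemma follows from this bound, Markov's inequality, (4.2) and (2.2). ∎

*Proof of Proposition 4.1.* Being $\beta$-covered is an increasing property of the crossings, and $\chi(u)=\chi(\ell)+O(1)$. So (a) follows from Lemma 4.2 and Lemma 2.9(a). Part (b) follows from Lemma 4.2 with $\varepsilon=1/4$ and Lemma 2.9(b).

For (c), note that $s\le\chi(\ell)\le C\log\ell$. Put $\ell'=\ell/(100s)$, and choose a separated family of $\lceil s^2\rceil$ subcells of radius $\ell'$. We have $\chi(\ell')\ge\chi(\ell)-2\log(100s)$. By Lemma 2.5(a), for large $s$, all these subcells satisfy
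$$h^+(Q')\le h^+(Q)+s/2\le\chi(\ell')-K_0,$$
except on an event of conditional probability at most $Cs^2\exp(-cs^2/(\log s)^2)$.

The $\sigma$-algebra of the subcells contains $\mathcal F$. Given this larger $\sigma$-algebra, their cores are $\beta$-covered independently. Outside the exceptional event, each is $\beta$-covered with probability at most $1/2$, by (b). So the core of $Q$ is $\beta$-covered with conditional probability at most
$$Cs^2\exp\big(-cs^2/(\log s)^2\big)+2^{-s^2}\le\exp(-s^{3/2})$$
for large $s$. ∎

## Appendix A. Proof of Proposition 1.3

Cut the first $kq$ steps into $k$ blocks of $q$ steps, with $q$ large. By Theorem 1.1 there is $c_3$ with $\mathbb P(R_q>c_3r_q)\ge1/2$. The blocks have independent increments, so, as in the proof of the lower deviation bound in [13],
$$\mathbb P(R_{kq}\le c_3r_q)\le2^{-k}.\tag{A.1}$$

For the opposite bound we make the walk move steadily in one direction. Measure the first coordinate in each block from the start of that block. Call the block *straight* if this coordinate stays in $[-\sqrt q,6\sqrt q]$ and ends above $4\sqrt q$. This has probability at least a constant $p>0$.

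Call two consecutive blocks a *bad pair* if together they cover a disc of radius $C_2r_q$. By Theorem 1.1 we can fix $C_2$ so that this has probability at most $p^2/4$. Let $E(k,q)$ be the event that the first $k$ blocks are straight and contain no bad pair, and let $a_k$ be its probability.

The pair of blocks $k$ and $k+1$ is independent of the first $k-1$ blocks. Hence
$$a_{k+1}\ge p\,a_k-\tfrac{p^2}4\,a_{k-1},\qquad a_0=1,\quad a_1\ge p.$$
By induction, $a_{k+1}\ge\frac p2a_k$. On $E(k,q)$, blocks that are not consecutive are at distance at least $\sqrt q$, which exceeds $2C_2r_q$. So for $k\ge2$,
$$E(k,q)\subset\{R_{kq}\le C_2r_q\},\qquad\mathbb P(E(k,q))\ge(p/2)^k.\tag{A.2}$$

If $q\asymp n/k$ and $k\le Cn^{4/5}$, then $r_q\asymp k^{-1/4}r_n$. The upper bound in (1.2) follows from (A.1) with $k=\lfloor cx^4\rfloor$ and $q=\lfloor n/k\rfloor$; it is trivial when $k=0$. The lower bound follows from (A.2) with $k=\lceil Cx^4\rceil$ and $q=\lceil n/k\rceil$.

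Apply the upper bound in (1.2) with $n=2^j$ and $x^4=C\log j$. The Borel–Cantelli lemma and the monotonicity of $R_n$ show that the lower limit in (1.3) is positive.

To see that it is finite, put $q_j=j^{2j}$, $k_j=\lceil c\log j\rceil$ and $E_j=E(k_j,q_j)$ for large $j$. If $c$ is small, then $\sum_j\mathbb P(E_j)=\infty$ by (A.2). For $i<j$, the event $E_i$ depends only on the first of the blocks that define $E_j$. Dropping the conditions of $E_j$ that involve this block gives
$$\mathbb P(E_i\cap E_j)\le\mathbb P(E_i)\,\mathbb P(E(k_j-1,q_j))\le\tfrac2p\,\mathbb P(E_i)\,\mathbb P(E_j).$$
By the Kochen–Stone lemma, $E_j$ occurs infinitely often with positive probability. Since $k_j\asymp\log\log(k_jq_j)$, the lower limit in (1.3) is finite on that event.

Finally, permuting the first $t$ steps changes the range only inside $D(0,t)$. Any disc of large radius $R$ contains a disc of radius $R/3$ that avoids $D(0,t)$. So finiteness of the lower limit is an exchangeable event, and it has probability one by the Hewitt–Savage law. ∎

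## References

[1] Y. Abe. Maximum and minimum of local times for two-dimensional random walk. *Electron. Commun. Probab.* 20 (2015).

[2] Y. Abe. Second-order term of cover time for planar simple random walk. *J. Theoret. Probab.* 34 (2021).

[3] D. Belius, J. Rosen, O. Zeitouni. Tightness for the cover time of the two dimensional sphere. *Probab. Theory Related Fields* 176 (2020).

[4] M. Biskup, O. Louidor. Extreme local extrema of two-dimensional discrete Gaussian free field. *Comm. Math. Phys.* 345 (2016).

[5] F. Comets, C. Gallesco, S. Popov, M. Vachkovskaia. On large deviations for the cover time of two-dimensional torus. *Electron. J. Probab.* 18 (2013).

[6] A. Dembo, Y. Peres, J. Rosen. How large a disc is covered by a random walk in $n$ steps? *Ann. Probab.* 35 (2007).

[7] A. Dembo, Y. Peres, J. Rosen, O. Zeitouni. Thick points for planar Brownian motion and the Erdős–Taylor conjecture on random walk. *Acta Math.* 186 (2001).

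[8] A. Dembo, Y. Peres, J. Rosen, O. Zeitouni. Cover times for Brownian motion and random walks in two dimensions. *Ann. of Math.* 160 (2004).

[9] J. Ding, R. Roy, O. Zeitouni. Convergence of the centered maximum of log-correlated Gaussian fields. *Ann. Probab.* 45 (2017).

[10] J. Ding, O. Zeitouni. Extreme values for two-dimensional discrete Gaussian free field. *Ann. Probab.* 42 (2014).

[11] N. Eisenbaum, H. Kaspi, M. B. Marcus, J. Rosen, Z. Shi. A Ray–Knight theorem for symmetric Markov processes. *Ann. Probab.* 28 (2000).

[12] P. Erdős, S. J. Taylor. Some problems concerning the structure of random walk paths. *Acta Math. Acad. Sci. Hungar.* 11 (1960).

[13] C. Hao, X. Li, I. Okada, Y. Zheng. Favorite sites for simple random walk in two and more dimensions. arXiv preprint (2024).

[14] A. Jego. Critical Brownian multiplicative chaos. *Probab. Theory Related Fields* 180 (2021).

[15] J. Komlós, P. Major, G. Tusnády. An approximation of partial sums of independent RV's and the sample DF. I. *Z. Wahrsch. Verw. Gebiete* 32 (1975).

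[16] G. F. Lawler, V. Limic. *Random Walk: A Modern Introduction.* Cambridge University Press, 2010.

[17] O. Louidor, S. Saglietti. Tightness for the cover time of wired planar domains. arXiv preprint (2024).

[18] O. Louidor, S. Saglietti. A limit in law for the cover time and last visited vertex of wired planar domains. arXiv:2602.21277.

[19] S. Popov, A. Teixeira. Soft local times and decoupling of random interlacements. *J. Eur. Math. Soc.* 17 (2015).

[20] P. Révész. *Random Walk in Random and Non-Random Environments.* World Scientific, 1990.

[21] J. Rosen. Tightness for thick points in two dimensions. *Electron. J. Probab.* 28 (2023). arXiv:2203.14394.

[22] Y. Zhou. A limit law for the cover time of the two-dimensional discrete torus. arXiv:2610.01852.
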